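\documentclass[12pt]{amsbook}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[chapter]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cB}{\mathcal B}
\newcommand{\fa}{\mathfrak a}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Quantization of $H_T$-Vertex Poisson Algebras:\\ the Toda Pencil and a Counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $H_T$ be the group algebra of the shift $T$ of a one-dimensional lattice. Bergvelt quantized the linear Hamiltonian structure of the infinite Toda lattice by an $H_T$-vertex algebra. We extend this to the pencil spanned by the linear and the quadratic Toda structures. We then show that it cannot be extended to all Hamiltonian structures: a free difference algebra on 17 generators carries a bracket of degree four that has no quantization. The example comes from a polynomial Poisson structure on $\C^{17}$ whose arc space cannot be deformed to a vertex algebra. So the vertex algebra analog of Kontsevich's quantization theorem is false. The same example contradicts Tamarkin's formality conjecture for chiral algebras.
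\end{abstract}

\maketitle
\tableofcontents

\chapter{Introduction}

\section{$H_T$-Vertex Algebras and the Quantization Problem}

We begin by recalling the setting; for ordinary vertex algebras see Kac (\cite{Kac98}). Put $H_T=\C[T,T^{-1}]$. Bergvelt (\cite{Ber05}, \cite{Ber06}) described Hamiltonian structures of lattice equations by \emph{$H_T$-vertex Poisson algebras}. These amount to Poisson algebras $P$ with an automorphism $T$ such that, for given $f,g$, the bracket $\{T^nf,g\}$ vanishes for almost all $n$; cf.\ Golenishcheva-Kutuzova and Kac (\cite{GKK98}) and De Sole, Kac, Valeri and Wakimoto (\cite{DSKVW}).

The basic example is $\C[B_n,C_n]_{n\in\Z}$, where $T$ raises the index by one, with the \emph{Toda pencil}
\begin{equation}\label{eq:pencil}
\begin{aligned}
\{C_n,B_n\}&=(c_1+c_2B_n)C_n, &\quad \{B_n,B_{n+1}\}&=c_2C_{n+1},\\
\{B_n,C_{n+1}\}&=(c_1+c_2B_n)C_{n+1}, & \{C_n,C_{n+1}\}&=c_2C_nC_{n+1}.
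\end{aligned}
\end{equation}
Here $c_1,c_2\in\C$. Throughout, brackets of generators that do not follow from the listed ones by skew-symmetry are zero.

Bergvelt introduced $H_T$-vertex algebras as the quantum counterparts of such structures. His examples, the affine algebras and the algebra $\mathrm{VToda}$ belonging to $c_2=0$, are induced modules of Lie algebras, so the construction needs a linear bracket. It is natural to ask whether every Hamiltonian structure on a free difference algebra has a quantization (Definition \ref{def:quant}).

For ordinary vertex algebras and chiral algebras the quantization problem goes back to Beilinson and Drinfeld (\cite{BD04}) and Li (\cite{Li04}). The model is the theorem of Kontsevich (\cite{Kon03}) that every Poisson structure on affine space has a star product. Tamarkin (\cite{Tam02}) conjectured a chiral formality theorem, which would give the analogous statement for free differential algebras. Khan and Zeng (\cite{KZ25}) proposed an approach through a three-dimensional sigma model. Butson and Nair (\cite{BN26}) developed the obstruction theory, and showed that for an affine symplectic variety the obstructions lie in $H^4_{\mathrm{dR}}$. For cotangent bundles the obstruction is the characteristic class of Gorbounov, Malikov and Schechtman (\cite{GMS04}). Such topological obstructions vanish on affine space, and chiral formality is left open in \cite{BN26}.

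\section{Results}

\begin{thm}\label{thm:toda}
For all $c_1,c_2$ the structure \eqref{eq:pencil} has a quantization.
\end{thm}

Our main result is that the general question has a negative answer.

\begin{thm}\label{thm:main}
There is a Poisson bracket on a polynomial algebra $P$ in $17$ variables, with coefficients of degree at most $4$, such that:
\begin{enumerate}
\item the $H_T$-vertex Poisson algebra $\bigotimes_{n\in\Z}P$, a free difference algebra on $17$ generators, has no quantization by $H_T$-vertex algebras;
\item the vertex Poisson algebra of functions on the arc space of $\operatorname{Spec}P$ has no quantization by ordinary vertex algebras.
\end{enumerate}
\end{thm}

No grading or conformal symmetry is required of the quantizations. All variables are even. We do not decide whether counterexamples of degree two or three exist, and we do not treat the cubic Toda structure.

In Chapter \ref{chap:local} we identify $H_T$-vertex algebras with ordinary vertex algebras having an automorphism of finite range. Chapter \ref{chap:toda} proves Theorem \ref{thm:toda}. Chapter \ref{chap:counter} proves Theorem \ref{thm:main} and ends with the application to Tamarkin's conjecture.

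\chapter{$H_T$-Vertex Algebras and Local Automorphisms}\label{chap:local}

\section{Introduction}

In an ordinary vertex algebra we write $1$ for the vacuum and $\partial$ for the translation operator. We put $Y(a,z)=\sum a_{(n)}z^{-n-1}$ and $[a_\lambda b]=\sum_{n\ge0}\lambda^na_{(n)}b/n!$. Besides the commutator and iterate formulas for modes we use the Jacobi identity and the Wick formula:
\begin{align}
[a_\lambda[b_\mu c]]&=[[a_\lambda b]_{\lambda+\mu}c]+[b_\mu[a_\lambda c]],\label{eq:jacobi}\\
[a_\lambda (b_{(-1)}c)]&=[a_\lambda b]_{(-1)}c+b_{(-1)}[a_\lambda c]+\int_0^\lambda[[a_\lambda b]_\mu c]\,d\mu .\label{eq:wick}
\end{align}
We call an automorphism $T$ \emph{local} if for all $a,b$ we have $[(T^na)_\lambda b]=0$ for almost all $n\in\Z$. The aim of this chapter is to restate Bergvelt's axioms in these terms. That $H_T$-vertex algebras should be a kind of extension of ordinary ones was suggested at the end of \cite{Ber06}.

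\section{Local Expansions of Distributions}

Let $M\subset\C[\tau]$ be the multiplicative set generated by the $\tau-n$, $n\in\Z$, and let $K=M^{-1}\C[\tau]$. A $V$-valued distribution is a linear map $K\to V$. It has \emph{rational singularities} if it kills $m\C[\tau]$ for some $m\in M$. A \emph{field} is an $\operatorname{End}(V)$-valued distribution that has rational singularities on each vector.

Let $\mathbb A(V)$ be the space of families $(D_n(z))_{n\in\Z}$ in $V((z))$ of which almost all members lie in $V[[z]]$.

\begin{lem}\label{lem:adele}
The formula $D(g)=\sum_n\Res_z D_n(z)g(n+z)$ identifies $\mathbb A(V)$ with the space of distributions with rational singularities.
\end{lem}

\begin{proof}
By the Chinese remainder theorem, the polar parts of the $D_n$ correspond bijectively to the linear maps $\C[\tau]\to V$ that kill some $m\C[\tau]$. If there are no polar parts, then $D$ vanishes on $\C[\tau]$, and the Taylor coefficients of the $D_n$ are its values on the $(\tau-n)^{-j-1}$, $j\ge0$. These functions form a basis of $K/\C[\tau]$.
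\end{proof}

We call $D_n$ the $n$th component of $D$. Fields $a,b$ are \emph{mutually rational} if $\phi(\tau_1-\tau_2)[a(\tau_1),b(\tau_2)]=0$ for some nonzero polynomial $\phi$.

\begin{lem}\label{lem:rational}
This equation holds if and only if
\[
\phi(m-n+z-w)[a_m(z),b_n(w)]=0\quad\text{for all }m,n\in\Z .
\]
\end{lem}

\begin{proof}
Take the $m\C[\tau]$, $m\in M$, as basic neighborhoods of $0$ in $K$. The completion is $\mathbb A(\C)$. Distributions with rational singularities are the continuous maps to the discrete space $V$, so they extend to $\mathbb A(\C)$.

Fix $v\in V$. The expressions $\phi\,a(\tau_1)b(\tau_2)v$ and $\phi\,b(\tau_2)a(\tau_1)v$ define separately continuous bilinear maps $L_1,L_2$ on $\mathbb A(\C)$. There is an open subspace $U$ with $L_1(\cdot,U)=0=L_2(U,\cdot)$. If $L_1=L_2$ on $K\times K$, the common restriction factors through $K/(K\cap U)=\mathbb A(\C)/U$ in each argument. By separate continuity both $L_i$ are the pullback of this map, so their components agree. Conversely, equality of components means $L_1=L_2$ on finitely supported families of Laurent polynomials, and these are dense.
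\end{proof}

\section{Reformulation of the Axioms}

The Hopf algebra $\hat H_T=\C[T,T^{-1},\partial]$ acts on distributions by $(TD)_n=D_{n+1}$ and $(\partial D)_n=\partial_zD_n$. We use the $\hat H_T$-covariant form of Bergvelt's definition, described in the remark following it in \cite{Ber05}; his examples are of this form. Thus an \emph{$H_T$-vertex algebra} is an $\hat H_T$-module $V$ with a vector $1$ and a linear assignment of mutually rational fields $Y(a,\tau)$, $a\in V$, subject to vacuum, covariance and skew-symmetry axioms. In components these read
\begin{gather}
Y_n(1,z)=\mathrm{id},\quad Y_n(a,z)1\in V[[z]],\quad Y_0(a,z)1|_{z=0}=a,\label{eq:vac}\\
Y_n(Ta,z)=Y_{n+1}(a,z),\quad Y_n(\partial a,z)=\partial_zY_n(a,z),\label{eq:cov}\\
Y_n(a,z)b=e^{z\partial}T^n\,Y_{-n}(b,-z)a.\label{eq:skew}
\end{gather}
Here $(e^{z\partial}T^n)_n$ is the exponential operator of $\hat H_T$.

\begin{thm}\label{thm:dictionary}
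The formulas $Y(a,z)=Y_0(a,z)$ and $Y_n(a,z)=Y(T^na,z)$ give a bijection between $H_T$-vertex algebra structures on $V$ and ordinary vertex algebra structures on $V$ together with a local automorphism $T$.
\end{thm}

\begin{proof}
Let $V$ be an $H_T$-vertex algebra and put $Y=Y_0$. By \eqref{eq:vac} and \eqref{eq:cov} we have $T1=1$ and $\partial1=0$. Differentiating \eqref{eq:skew} for $n=0$ gives $[\partial,Y(a,z)]=\partial_zY(a,z)$. By Lemma \ref{lem:rational},
\[
\phi(n+z-w)[Y(T^na,z),Y(b,w)]=0 .
\]
Write $\phi(n+z-w)$ as $(z-w)^{d_n}$ times a unit of $\C[[z,w]]$. Applied to a vector, the two products in the commutator lie in $V((z))((w))$ and $V((w))((z))$. These spaces and their intersection are $\C[[z,w]]$-modules, so the unit can be cancelled. For $n=0$ this gives locality, so $V$ is a vertex algebra. Since $d_n=0$ for almost all $n$, $T$ is local. Finally, computing $Y(T^na,z)b$ from \eqref{eq:skew} with index $n$ and with index $0$ gives $T^nY(T^{-n}b,-z)a=Y(b,-z)T^na$. So $T$ is an automorphism.

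Conversely, let $T$ be a local automorphism of a vertex algebra. The $Y(T^na,z)$ are the components of a field, by Lemma \ref{lem:adele}. Equations \eqref{eq:vac}--\eqref{eq:skew} follow from their ordinary counterparts. Lemma \ref{lem:rational} applies with $\phi=\prod_{|n|\le d}(\tau-n)^d$ for large $d$.
\end{proof}

\section{Quantizations}

For a commutative algebra $P$ let $JP$ be the differential algebra freely generated by $P$, i.e., the algebra of functions on the arc space. It is a commutative vertex algebra. A Poisson bracket on $P$ extends uniquely to a vertex Poisson structure on $JP$ with $\{f_\lambda g\}=\{f,g\}$ for $f,g\in P$, see Arakawa (\cite{Ara12}).

\begin{defn}\label{def:quant}
A \emph{quantization} of an $H_T$-vertex Poisson algebra $P$ is a sequence $V_N$, $N\ge1$, of $H_T$-vertex algebras over $\C[\hbar]/(\hbar^N)$, free as modules, such that
\begin{enumerate}
\item $V_{N+1}/\hbar^NV_{N+1}=V_N$, and $V_1=JP$ with its given $T$ and $\partial$;
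\item $[\hat f_\lambda\hat g]=\hbar\{f,g\}$ in $V_2$ for all lifts $\hat f,\hat g$ of $f,g\in P$.
\end{enumerate}
\end{defn}

Omitting $T$ gives the usual notion of a formal quantization of $JP$, as in \cite{Li04} and \cite{BN26}.

\begin{example}\label{ex:linear}
Suppose the bracket is linear, so that $P=\operatorname{Sym}\mathfrak g$ for a Lie algebra $\mathfrak g$ with automorphism $T$. Take the level zero vacuum module of the loop algebra of $\mathfrak g$, with the bracket multiplied by $\hbar$. Then $T$ acts on it as a local automorphism, and Theorem \ref{thm:dictionary} and the Poincar\'e--Birkhoff--Witt theorem give a quantization. For \eqref{eq:pencil} with $(c_1,c_2)=(1,0)$ and $\hbar=1$ this module is $\mathrm{VToda}$.
\end{example}

\chapter{Quantization of the Toda Pencil}\label{chap:toda}

\section{The Volterra Vertex Algebra}

By Example \ref{ex:linear} we may assume $c_2\ne0$. We first quantize the Volterra bracket $\{x_i,x_{i+1}\}=c_2x_ix_{i+1}$, by a special case of the bicharacter construction of Borcherds (\cite{Bor01}). Then we use the classical Miura map from the Volterra to the Toda lattice, see Kupershmidt (\cite{Kup85}) or Suris (\cite{Sur97}).

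Let $U_N=\C[\partial^jx_i]_{i\in\Z,\,j\ge0}\otimes\C[\hbar]/(\hbar^N)$, and write $y(z)=e^{z\partial}y$ for $y\in U_N$. Put $\varphi_\pm(z)=1\pm c_2\hbar/z$. Let $\varphi_{i,i\pm1}=\varphi_\pm$, and $\varphi_{ij}=1$ otherwise. Define algebra homomorphisms $\psi_i(z)\colon U_N\to U_N[z^{-1}]$ by
\[
\psi_i(z)x_j(w)=\varphi_{ij}(z-w)x_j(w),
\]
expanded in nonnegative powers of $w$. They commute with each other and satisfy $[\partial,\psi_i(z)]=\partial_z\psi_i(z)$, as one sees on the $x_j(w)$. The fields $X_i(z)=x_i(z)\psi_i(z)$ satisfy
\[
X_i(z)X_j(w)=\varphi_{ij}(z-w)\,x_i(z)x_j(w)\psi_i(z)\psi_j(w).
\]
Since $\varphi_{ij}(z)=\varphi_{ji}(-z)$, they are mutually local. They are translation covariant and $X_i(z)1=x_i(z)$. Their modes generate $U_N$ from $1$, since this is true modulo $\hbar$. These are the hypotheses of the existence theorem (\cite{Kac98}, Thm.~4.5), so $U_N$ is a vertex algebra with $Y(x_i,z)=X_i(z)$. The shift $Tx_i=x_{i+2}$ is a local automorphism.

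\section{The Miura Map}

\begin{proof}[Proof of Theorem \ref{thm:toda}]
Replacing $B_n$ by $B_n+c_1/c_2$, we may assume $c_1=0$. In $U_N$ put
\[
B_n=x_{2n}+x_{2n+1},\qquad C_n=x_{2n-1}x_{2n}.
\]
The field $C_n(z)\psi_{2n-1}(z)\psi_{2n}(z)$ is local with all $X_i$ and sends $1$ to $e^{z\partial}C_n$. By Dong's lemma and Goddard's uniqueness theorem (\cite{Kac98}, Lemma 3.2, Thm.~4.4) it equals $Y(C_n,z)$. So, for $y$ one of the $B_m,C_m$,
\begin{equation}\label{eq:Cope}
Y(C_n,z)y=\varphi(z)\,C_n(z)y,\qquad
\varphi=\begin{cases}\varphi_+&y=B_n,\ C_{n+1},\\ \varphi_-&y=B_{n-1},\ C_{n-1},\\ \varphi_+\varphi_-&y=C_n,\\ 1&\text{otherwise.}\end{cases}
\end{equation}
In $Y(B_n,z)B_n$ the two simple poles cancel. The only nonzero $[{B_n}_\lambda B_m]$ with $m\ge n$ is $[{B_n}_\lambda B_{n+1}]=c_2\hbar C_{n+1}$. Modulo $\hbar^2$ all these brackets are $\hbar$ times \eqref{eq:pencil}.

Write $\varphi^{-1}=1+\sum_{j\ge1}d_j\hbar^jz^{-j}$. By \eqref{eq:Cope} the series $\varphi^{-1}Y(C_n,z)y$ has no pole, so
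\[
(C_n)_{(m)}y=-\sum_{j\ge1}d_j\hbar^j(C_n)_{(m-j)}y,\qquad m\ge0 .
\]
Hence the commutator of any two modes of the $B_n,C_n$ is $\hbar$ times a sum of products of such modes, finite on each vector. As $\hbar$ is nilpotent, every word in these modes can be reordered. So the subalgebra $V_N$ generated by the $B_n,C_n$ is spanned over $\C[\hbar]/(\hbar^N)$ by ordered monomials in their negative modes, applied to $1$.

Modulo $\hbar$ these are, up to nonzero factors, the monomials in the $\partial^jB_n$ and $\partial^jC_n$. Consider the point where all $x_{2n}=1$ and all other variables of $U_1$ vanish. There
\[
d(\partial^jC_n)=d(\partial^jx_{2n-1}),\qquad d(\partial^jB_n)=d(\partial^jx_{2n})+d(\partial^jx_{2n+1}).
\]
These differentials are linearly independent, so the $\partial^jB_n,\partial^jC_n$ are algebraically independent. Therefore the ordered monomials are a basis of $V_N$. By Theorem \ref{thm:dictionary} the $V_N$ form a quantization.
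\end{proof}

\chapter{A Hamiltonian Structure without Quantization}\label{chap:counter}

\section{Overview}

For a simple Lie algebra every Casimir function lifts to the center of the affine vertex algebra at the critical level, by Feigin and Frenkel (\cite{FF92}). We use instead the Schr\"odinger algebra, the semidirect product of $\sltwo$ and the Heisenberg algebra. Its well known cubic Casimir $\Omega$ has lifts that commute with the Heisenberg currents. However, none of them transforms correctly under the dilation current.

We make $\Omega$ occur in one entry of a $2\times2$ matrix of brackets, so that a quantization has to lift it. Quantum corrections to the dilation weights could still hide the defect. The other three entries rule this out. The contradiction appears in the coefficient of $\hbar^4$ in a Jacobi identity. The two-loop anomalies of holomorphic-topological field theories (\cite{CWY18}, \cite{GKW24}) suggest looking at this order, but we use no field theory.

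\section{The Poisson Algebra}

The Schr\"odinger algebra has basis $E,F,H,u,v,t$ and brackets
\begin{gather*}
\{H,E\}=2E,\quad\{H,F\}=-2F,\quad\{E,F\}=H,\quad\{u,v\}=t,\\
\{H,u\}=u,\quad\{H,v\}=-v,\quad\{E,v\}=u,\quad\{F,u\}=v.
\end{gather*}
The element $t$ is Poisson central, and so is
\[
\Omega=t(H^2+4EF)+2(Huv+Ev^2-Fu^2).
\]
Put $a_1=t$. Adjoin central variables $a_2,b_1,b_2,s$, and variables $p_1,p_2,q_1,q_2$ with
\begin{equation}\label{eq:matrix}
\{q_1,p_1\}=b_1\Omega,\qquad \{q_j,p_i\}=b_ja_i\quad\text{for }(i,j)\ne(1,1).
\end{equation}
The right hand sides are central, so the Jacobi identity holds. This Poisson algebra is graded by the free Abelian group $\Gamma$ on $\epsilon,\alpha,\beta_1,\beta_2,\rho,\sigma$, with \emph{degrees}
\[
\begin{array}{c|c|c|c|c|c|c|c|c}
E,F,H&u,v&t&a_2&b_j&s&p_1&p_2&q_j\\ \hline
0&\epsilon&2\epsilon&\alpha&\beta_j&\sigma&2\epsilon+\rho&\alpha+\rho&\beta_j-\rho
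\end{array}
\]
Consider three homomorphisms $\Gamma\to\C$:
\begin{itemize}
\item $h$ is the coefficient of $\epsilon$;
\item $h'$ is the sum of the coefficients of $\rho$ and $\sigma$;
\item $k$ sends the basis to six algebraic numbers that are linearly independent over $\mathbb Q$.
\end{itemize}
Let $\fa$ be their span. For $x\in\fa$ and homogeneous $y$ write $\chi_y(x)=x(\deg y)$. Adjoin $h,h',k$ as commuting variables of degree $0$, with $\{x,y\}=\chi_y(x)y$. The result is the Poisson algebra $P$ of Theorem \ref{thm:main}. Note that
\begin{equation}\label{eq:separate}
\chi_t,\ \chi_{b_1},\ \chi_s\ \text{ form a basis of }\fa^*.
\end{equation}

We treat both parts of the theorem together. Let $\Lambda$ be $\Z$ or $\{0\}$, and let $Q=\bigotimes_{n\in\Lambda}P$, graded by $\bigoplus_{n\in\Lambda}\Gamma$. Different factors Poisson commute. We write $x^{[n]}$ for the copy of $x$ at site $n$. Symbols without superscript refer to site $0$.

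\section{Degrees and Weights}\label{sec:weights}

For use in Section \ref{sec:tamarkin} we allow coefficients in a nonzero commutative differential $\C$-algebra $\cO$. For Theorem \ref{thm:main} one takes $\cO=\C$. Let $V$ be a vertex algebra with the following properties.
\begin{itemize}
\item[(Q1)] $V$ contains $\cO[\hbar]/(\hbar^8)$, with $\partial\hbar=0$, as a central subalgebra and is free over it. Moreover $V/\hbar V=\cO\otimes JQ$.
\item[(Q2)] $[\hat f_\lambda\hat g]\equiv\hbar\{f,g\}$ modulo $\hbar^2$ for lifts of $f,g\in Q$.
\item[(Q3)] The $k^{[n]}$ have lifts $\hat k^{[n]}$ such that each vector is killed by almost all $\hat k^{[n]}_{(0)}$.
\end{itemize}
By Theorem \ref{thm:dictionary}, a quantization as in either part of Theorem \ref{thm:main} provides such a $V$; in (Q3) take $\hat k^{[n]}=T^n\hat k$. Note that all modes are $\cO$-linear, and $Y(fa,z)=(e^{z\partial}f)Y(a,z)$ for $f\in\cO$.

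Let $c$ be a transcendental number. Then $\hbar^{-1}\sum_nc^n\hat k^{[n]}_{(0)}$ is a well defined derivation of $V/\hbar^7V$. On each $\hbar^jV/\hbar^{j+1}V$ it is diagonalizable, and its eigenvalues distinguish the degrees. So it is locally finite, and its generalized eigenspaces define a grading of $V/\hbar^7V$ that lifts the grading of $\cO\otimes JQ$.

From now on we replace $V$ by $V/\hbar^7V$. We choose homogeneous lifts of the variables, denote them by the same letters and call them \emph{generators}. A \emph{word} is an element
\[
\hbar^jx^1_{(n_1)}\cdots x^l_{(n_l)}1,
\]
where the $x^i$ are generators and $n_i\in\Z$. It has \emph{length} $l$ and \emph{weight} $j+l$. Order the negative modes of the generators, with those of the $b_j$ before those of the $a_i$. A \emph{monomial} is an ordered word in negative modes with $j\le6$. By (Q1) the monomials are an $\cO$-basis of $V$. Let $\cF^m$ be the $\cO$-span of the monomials of weight at least $m$.

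In the degree of a generator all coefficients other than that of $\rho$ are nonnegative. From this one reads off the following facts.
\begin{itemize}
\item[(D1)] Each of $a_i,b_j,p_i,q_j$ is the only generator of its degree. A monomial of degree $0$ involves only generators of degree $0$.
\item[(D2)] Apart from derivatives and factors of degree $0$, a monomial of degree $\deg(b_ja_i)$ is $b_ja_i$, or $q_jp_i$, or (if $i=1$) $b_j$ times two of $u,v$.
\end{itemize}
In particular $[{q_1}_\lambda p_1]\in\cF^4[\lambda]$, because $\hbar b_1\Omega$ has weight $5$.

Let $V'$ be the subalgebra of elements whose degrees do not involve $\alpha$ and $\beta_2$. It is spanned by the monomials free of $a_2,p_2,b_2,q_2$. Let $\cI^m\subset V'$ be the sum of $\cF^{m+2}\cap V'$ and the span of the monomials in $\cF^m\cap V'$ that contain $p_1$ or $q_1$.

\begin{lem}\label{lem:filtration}
For all $n\in\Z$ we have $(\cF^m)_{(n)}\cF^l\subset\cF^{m+l}$. The $n$th product of an element of $\cI^m$ and an element of $\cF^l\cap V'$, in either order, lies in $\cI^{m+l}$.
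\end{lem}

\begin{proof}
By the iterate formula, a mode of a word of length $l$ is a sum of products of modes of the same $l$ generators, finite on each vector. So it suffices to show two things: a word of weight $m$ lies in $\cF^m$, and it lies in $\cI^m$ if it is a word in the generators of $V'$ containing $p_1$ or $q_1$.

The brackets of $Q$ have no constant terms. By (Q2), the commutator of two modes of generators is therefore an $\cO$-combination of terms $\hbar^j\cdot(\text{product of $l$ modes})$ with $j\ge1$ and $j+l\ge2$. Reorder a word, moving the nonnegative modes to the right. The correction terms have no smaller weight and a higher power of $\hbar$. Descending induction on the power of $\hbar$ proves the first claim.

For the second we use the same induction. The commutator of a mode of $p_1$ with a mode of $q_1$ raises the weight by at least two. Any other commutator in $V'$ involving $p_1$ or $q_1$ has a nonzero coefficient of $\rho$ in its degree, so each of its terms again contains $p_1$ or $q_1$.
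\end{proof}

So $G=\bigoplus_mG^m$, $G^m=\cF^m/\cF^{m+1}$, is a vertex algebra. In $G$ the generators satisfy
\begin{equation}\label{eq:affine}
[x_\lambda y]=\hbar[x,y]+\hbar^2\kappa_\lambda(x,y),\qquad\kappa_\lambda(x,y)\in\cO[\lambda],
\end{equation}
where $[x,y]$ is the linear part of $\{x,y\}$. The term $\kappa$ vanishes unless both $x$ and $y$ have degree $0$. The monomials containing some $p_i$ or $q_j$ span an ideal $\mathfrak J$ of $G$, and the other monomials span a subalgebra.

For generators $y,y'$ and $f=\sum f_{mn}\eta^m\xi^n\in\cO[\eta,\xi]$ we write
\[
f\pair{y}{y'}=\sum f_{mn}\,(\partial^my)_{(-1)}\partial^ny'.
\]
Finally we introduce the $\cO$-module of differences
\[
\cB=\{g(\xi+\lambda)-g(\xi)\mid g\in\cO[\xi]\}\subset\cO[\lambda,\xi].
\]
Every $f\in\cB$ satisfies $f(\lambda,0)+f(-\lambda,\lambda)=0$. Hence
\begin{equation}\label{eq:notdiff}
\lambda\xi+\lambda^2\notin\cB .
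\end{equation}

\section{The Cubic Casimir}

In this section we compute in $G$, in weights at most $6$. Multiplication by $\hbar$ embeds $G^m$ in $G^{m+1}$ for $m\le5$, so we may put $\hbar=1$. We write $x_n$ for $x_{(n)}$ and omit the vacuum.

The zero modes of each copy of $\sltwo$ define an action of $\sltwo$ that is trivial on $\cO$. By complete reducibility we can add elements of $\hbar\cO$ to the generators of that copy so that $x_0y=[x,y]$ for $x,y$ in it. This does not affect the filtrations, and we assume it done. If $y$ is a generator of degree $0$ outside the copy, then $x\mapsto x_0y\in\cO$ vanishes on commutators, so it is zero. Thus
\[
[x_0,y_n]=[x,y]_n
\]
for $x$ in any copy of $\sltwo$ and all generators $y$. In particular $x\mapsto h_nx$, for $n\ge0$, is an equivariant map $\sltwo\to\cO$, hence zero. So the modes of $h$ commute with those of $E,F,H$.

Define the $\sltwo$-invariant elements
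\begin{align*}
S&=H_{-1}^2+2E_{-1}F_{-1}+2F_{-1}E_{-1},\\
L&=H_{-1}(u_{-1}v_{-1}+v_{-1}u_{-1})+2E_{-1}v_{-1}^2-2F_{-1}u_{-1}^2,\\
W&=u_{-2}v_{-1}-v_{-2}u_{-1},
\end{align*}
and put $\hat\Omega=t_{-1}S+L-3W$. Its part of top length is $\Omega$.

\begin{lem}\label{lem:omega}
We have $[u_\lambda\hat\Omega]=[v_\lambda\hat\Omega]=0$ and
\[
[h_\lambda\hat\Omega]=2\hat\Omega-3(\lambda\partial+\lambda^2)t .
\]
\end{lem}

\begin{proof}
No $\kappa$ enters the following commutators. For $n\ge0$,
\begin{align*}
u_nS&=-2H_{-1}u_{n-1}-4E_{-1}v_{n-1}+3u_{n-2},\\
u_nL&=t_{n-1}(2H_{-1}u_{-1}+4E_{-1}v_{-1})\\
&\qquad-u_{n-1}(u_{-1}v_{-1}+v_{-1}u_{-1})+2v_{n-1}u_{-1}^2,\\
u_nW&=t_{n-1}u_{-2}-t_{n-2}u_{-1}.
\end{align*}
All three vanish for $n\ge2$. Using $[u_m,v_n]=t_{m+n}$ we find
\begin{align*}
u_0(t_{-1}S+L)&=3t_{-1}u_{-2}-3t_{-2}u_{-1}=3u_0W,\\
u_1(t_{-1}S+L)&=3t_{-1}u_{-1}-6t_{-1}u_{-1}=3u_1W.
\end{align*}
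So $u_n\hat\Omega=0$ for $n\ge0$. By invariance $v_n=[F_0,u_n]$ also kills $\hat\Omega$.

Clearly $h_0\hat\Omega=2\hat\Omega$. Let $n\ge1$. Then $h_nt_{-1}S=2t_{n-1}S=0$. For $x,y\in\{u,v\}$ we have $h_nx_{-1}y_{-1}=[x,y]_{n-2}$, which is skew in $x,y$; so $h_nL=0$. Finally $h_nW=u_{n-2}v_{-1}-v_{n-2}u_{-1}$. This equals $\partial t$ for $n=1$, equals $2t$ for $n=2$, and vanishes for $n\ge3$.
\end{proof}

Let $\Sigma$ be the set consisting of $u$, $v$ and all $t^{[n]}$, $b_1^{[n]}$, $s^{[n]}$. The next lemma says that no other lift removes the term $\lambda\partial+\lambda^2$.

\begin{lem}\label{lem:anomaly}
Let $\Psi\in G^5$ be a combination of monomials of degree $2\epsilon+\beta_1$, free of $p_1,q_1$, and equal to $b_1\Omega$ up to terms of length at most $3$. Suppose that $[x_\lambda\Psi]=0$ for all $x\in\Sigma$, and that
\[
[h_\lambda\Psi]=2\Psi+N\pair{b_1}{t},\qquad N\in\cO[\lambda,\eta,\xi].
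\]
Then $N|_{\eta=0}\notin\cB$.
\end{lem}

\begin{proof}
The element $\Psi'=\Psi-(b_1)_{-1}\hat\Omega$ has length at most $3$. By Lemma \ref{lem:omega} it commutes with $\Sigma$, and
\begin{equation}\label{eq:psiprime}
[h_\lambda\Psi']=2\Psi'+\bigl(N+3(\lambda\xi+\lambda^2)\bigr)\pair{b_1}{t}.
\end{equation}
Only finitely many sites occur in $\Psi'$. The product of the corresponding copies of $\sltwo$ acts locally finitely. It preserves the span of $\Sigma$, commutes with the $h_n$, and kills the last term of \eqref{eq:psiprime}. So we may replace $\Psi'$ by its invariant component.

Let $\psi$ be the length $3$ part of $\Psi'$, viewed as a differential polynomial. By (D2) and invariance, its terms are, up to derivatives, of the form $xb_1t$ with $x$ in some $\fa^{[n]}$, or $b_1$ times two of $u,v$. Taking top length parts, we have $\{y_\lambda\psi\}=0$ for $y\in\Sigma$.

Suppose a variable $x$ from some $\fa^{[n]}$ occurs in $\psi$, and let $m$ be the highest order of derivative with which such variables occur. For $y\in\Sigma\setminus\{u,v\}$ the coefficient of $\lambda^m$ in $\{y_\lambda\psi\}$ is
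\[
-y\sum_x\chi_y(x)\frac{\partial\psi}{\partial x^{(m)}},
\]
where $x$ runs over all $h^{[n]},h'^{[n]},k^{[n]}$. By \eqref{eq:separate} all these partial derivatives vanish, a contradiction. Now $\{u_\lambda\psi\}=\sum_m\frac{\partial\psi}{\partial v^{(m)}}(\lambda+\partial)^mt$, and the highest power of $\lambda$ shows that $v$ does not occur. In the same way $u$ does not occur. So $\psi=0$.

Hence $\Psi'=g\pair{b_1}{t}$ for some $g\in\cO[\eta,\xi]$, and \eqref{eq:psiprime} becomes
\[
N+3(\lambda\xi+\lambda^2)=2g(\eta,\xi+\lambda)-2g(\eta,\xi).
\]
Put $\eta=0$ and use \eqref{eq:notdiff}.
\end{proof}

\section{The Three Quadratic Brackets}

We return to $V$. By (Q2) and (D1), for $y\in\{a_i,b_j,p_i,q_j\}$ we have
\begin{equation}\label{eq:A}
[h_\lambda y]\equiv\hbar\chi_y(h)y+\hbar^2A_y(\lambda,\partial)y\mod\cF^4,
\end{equation}
where $A_y(\lambda,\partial)=\sum_nA_{y,n}(\lambda)\partial^n$ with $A_{y,n}\in\cO[\lambda]$. These are the quantum corrections to the dilation weights. Put $A_y^*(\lambda)=\sum_n(-\lambda-\partial)^nA_{y,n}(\lambda)\in\cO[\lambda]$, and
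\[
N_{ij}=A^*_{q_j}(\lambda)+A_{p_i}(\lambda,\eta+\xi)-A_{b_j}(\lambda,\eta)-A_{a_i}(\lambda,\xi).
\]
Note that $\chi_{b_j}(h)=\chi_{q_j}(h)=0$. We write $\chi_i=\chi_{a_i}(h)=\chi_{p_i}(h)$, so $\chi_1=2$ and $\chi_2=0$. Since $[{b_j}_\lambda a_i]\in\cF^4[\lambda]$, the Wick formula \eqref{eq:wick} gives
\begin{equation}\label{eq:hba}
[h_\lambda\pair{b_j}{a_i}]\equiv\bigl(\hbar\chi_i+\hbar^2A_{b_j}(\lambda,\eta)+\hbar^2A_{a_i}(\lambda,\xi)\bigr)\pair{b_j}{a_i}\mod\cF^5 .
\end{equation}

\begin{lem}\label{lem:N11}
$N_{11}|_{\eta=0}\in\cB$.
\end{lem}

\begin{proof}
Let $(i,j)\ne(1,1)$. By \eqref{eq:matrix} and (D2),
\[
[{q_j}_\mu p_i]\equiv\hbar\pair{b_j}{a_i}+\hbar^2R_\mu\pair{b_j}{a_i}+Z_\mu\mod\cF^5,
\]
where $R_\mu\in\cO[\mu,\eta,\xi]$, and $Z_\mu$ consists of monomials of weight $4$ containing $q_j$ and $p_i$.

Consider \eqref{eq:jacobi} for $h,q_j,p_i$ at $\mu=0$, modulo $\cF^6$. The contributions of $Z_\mu$, and of the $\cF^4$-remainders in \eqref{eq:A} for $q_j$ and $p_i$, lie in $\cF^5$. Their classes in $G^5$ belong to the ideal $\mathfrak J$. So they do not affect the coefficient of $\hbar^3\pair{b_j}{a_i}$. By \eqref{eq:hba} and \eqref{eq:affine}, this coefficient on the left hand side is
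\[
A_{b_j}(\lambda,\eta)+A_{a_i}(\lambda,\xi)+\chi_iR_0(\eta,\xi+\lambda).
\]
By sesquilinearity, on the right hand side it is
\[
A^*_{q_j}(\lambda)+A_{p_i}(\lambda,\eta+\xi)+\chi_iR_0(\eta,\xi).
\]
So $N_{ij}|_{\eta=0}\in\cB$ for $(i,j)\ne(1,1)$. At $\eta=0$ the polynomial $N_{ij}$ is the sum of a term depending only on $i$ and a term depending only on $j$. Therefore $N_{11}=N_{12}+N_{21}-N_{22}$ at $\eta=0$.
\end{proof}

\section{The Quartic Bracket}

We abbreviate $p=p_1$, $q=q_1$, $b=b_1$. Let $r\in\cO$ be the coefficient of the monomial $\hbar^2b_{(-1)}t$ in $q_{(0)}p$.

\begin{prop}\label{prop:r}
If \textup{(Q1)--(Q3)} hold, then $\partial r\ne0$.
\end{prop}

\begin{proof}
By (D2) we can write
\begin{equation}\label{eq:Phi}
[q_\mu p]\equiv\hbar^2R_\mu\pair bt+\Psi_\mu\mod\cI^4 .
\end{equation}
Here $R_\mu\in\cO[\mu,\eta,\xi]$, and $\Psi_\mu$ is a combination of monomials of weight $5$, free of $p,q$, whose length $4$ part is $\hbar b\Omega$.

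We use \eqref{eq:jacobi} for triples $x,q,p$ in $V'$, modulo $\cI^5$. So we retain only the monomials free of $p,q$ of weights $5$ and $6$. By Lemma \ref{lem:filtration} the remainder in \eqref{eq:Phi} does not contribute. Neither do terms of $[x_\lambda q]$ or $[x_\lambda p]$ lying in $\cF^4$: for the $x$ used below these contain $q$ or $p$, and so lie in $\cI^4$.

First take $x\in\fa$. In weight $5$ we find, using \eqref{eq:affine},
\[
\chi_b(x)R_\mu(\eta+\lambda,\xi)+\chi_t(x)R_\mu(\eta,\xi+\lambda)
=\chi_q(x)R_{\lambda+\mu}(\eta,\xi)+\chi_p(x)R_\mu(\eta,\xi).
\]
For $x=h$ this says that $R$ does not depend on $\xi$. For $x=h'$ it says that $R$ does not depend on $\mu$. Since $\chi_b+\chi_t=\chi_q+\chi_p$ and $\chi_b(k)\ne0$, the case $x=k$ then shows that $R$ does not depend on $\eta$. So $R=r$.

Next take $x\in\Sigma$ and $y\in\{b,t,p,q\}$. Then $\{x,y\}=0$, and no monomial of length less than two has degree $\deg x+\deg y$. So $[x_\lambda y]\in\cF^4[\lambda]$, and the right hand side of \eqref{eq:jacobi} vanishes modulo $\cI^5$. By \eqref{eq:wick} we also have $\hbar^2[x_\lambda\pair bt]\in\cF^7[\lambda]$. As the monomials without any $p_i,q_j$ span a subalgebra of $G$, it follows that
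\[
[x_\lambda\Psi_0]=0\quad\text{in }G,\qquad x\in\Sigma .
\]

Finally take $x=h$ and $\mu=0$, and suppose $\partial r=0$. By \eqref{eq:hba} the left hand side of \eqref{eq:jacobi} is
\[
r\bigl(2\hbar^3+\hbar^4A_b(\lambda,\eta)+\hbar^4A_t(\lambda,\xi)\bigr)\pair bt+[h_\lambda\Psi_0].
\]
By \eqref{eq:A} the right hand side is
\[
r\bigl(2\hbar^3+\hbar^4A_q^*(\lambda)+\hbar^4A_p(\lambda,\eta+\xi)\bigr)\pair bt+2\hbar\Psi_0 .
\]
Here $\partial r=0$ was used to move $r$ past $A_p(\lambda,\partial)$. So in $G$ we have
\[
[h_\lambda\Psi_0]=2\hbar\Psi_0+\hbar^4\,rN_{11}\pair bt .
\]
Lemma \ref{lem:anomaly} gives $rN_{11}|_{\eta=0}\notin\cB$. This contradicts Lemma \ref{lem:N11}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A quantization would satisfy (Q1)--(Q3) with $\cO=\C$, where $\Lambda=\Z$ for part (1) and $\Lambda=\{0\}$ for part (2). But then $\partial r=0$, contrary to Proposition \ref{prop:r}.
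\end{proof}

\section{Tamarkin's Formality Conjecture}\label{sec:tamarkin}

Chiral algebras on the affine line need not be translation invariant. On global sections, a unital one is a vertex algebra containing $\cO=\C[z]$, with $\partial z=1$, as a central subalgebra; see Huang and Lepowsky (\cite{HL96}). In that case $r$ might depend on $z$. We deal with this by adding a parameter.

Let $\{\,,\}'$ be the bracket on $P$ whose only nonzero value on generators is $\{q_1,p_1\}'=b_1t$. Every linear combination of $\{\,,\}$ and $\{\,,\}'$ is Poisson, since in \eqref{eq:matrix} we may add any multiple of $t$ to $\Omega$. Put
\[
\mathcal A=\cO[\hbar,\theta,\partial\theta,\partial^2\theta,\dots]/\mathfrak m^8,\qquad
\mathfrak m=(\hbar,\theta,\partial\theta,\dots).
\]
Then $\pi=\hbar\{\,,\}+\theta\{\,,\}'$ defines an $\mathcal A$-linear vertex Poisson bracket on $\mathcal A\otimes JP$.

\begin{cor}\label{cor:family}
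There is no vertex algebra $V$, free over a central subalgebra $\mathcal A$, such that $V/\mathfrak mV=\cO\otimes JP$ and the $\lambda$-bracket of $V$ equals $\pi$ modulo $\mathfrak m^2$.
\end{cor}

\begin{proof}
We first check that in the situation of (Q1), (Q2) the coefficient $r$ can be computed with arbitrary lifts of the variables. Replace each lift $x$ by $x+\hbar\phi(x)$. The $\hbar^2$-term of $q_{(0)}p$ then changes in two ways. The brackets of $\phi(q)$ with $p$ and of $q$ with $\phi(p)$ are added; these lie in the differential ideal generated by $p,q,a_2,b_2$ and $b\Omega$. Also $\hbar b\Omega$ is expanded in the new monomials, which adds terms of length at least $3$. Neither change involves the monomial $bt$.

Suppose $V$ exists, and fix lifts in $V$. For $f\in\cO$ the substitution $\partial^n\theta\mapsto\hbar^2\partial^nf$ gives a quotient of $V$ satisfying (Q1)--(Q3) with $\Lambda=\{0\}$. Let $r(f)$ be its coefficient $r$. Terms of $\mathfrak m^2$ that involve $\theta$ or its derivatives become divisible by $\hbar^3$, so $r(f)=r(0)+f$. The choice $f=-r(0)$ contradicts Proposition \ref{prop:r}.
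\end{proof}

Conjecture 4.1 of \cite{Tam02} states that the deformation complex of a free commutative chiral algebra is connected to its cohomology by a chain of perfect quasi-isomorphisms. By Theorem 4.2 there, such a chain gives, over every nilpotent differential algebra such as $\mathcal A$, a bijection between isomorphism classes of deformations and of vertex Poisson (coisson) brackets that vanish modulo $\mathfrak m$. After composing with an automorphism of the cohomology, we may assume that the chain induces the identity on cohomology. The deformation attached to $\pi$ then has bracket $\pi$ to first order. Corollary \ref{cor:family} excludes this, so the conjecture fails on the affine line for $17$ generators.

\begin{thebibliography}{DSKVW}

\bibitem[Ara12]{Ara12}
T.~Arakawa, \emph{A remark on the $C_2$-cofiniteness condition on vertex algebras}, Math. Z. \textbf{270} (2012), 559--575.

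\bibitem[BD04]{BD04}
A.~Beilinson and V.~Drinfeld, \emph{Chiral algebras}, AMS Colloquium Publications, vol.~51, 2004.

\bibitem[Ber05]{Ber05}
M.~J. Bergvelt, \emph{$H_T$-vertex algebras and the infinite Toda lattice}, arXiv:math/0505289.

\bibitem[Ber06]{Ber06}
M.~J. Bergvelt, \emph{$H_T$-vertex algebras}, arXiv:math/0602671.

\bibitem[BN26]{BN26}
D.~Butson and S.~Nair, \emph{On the deformation theory of chiral quantizations}, arXiv:2606.27341.

\bibitem[Bor01]{Bor01}
R.~E. Borcherds, \emph{Quantum vertex algebras}, Adv. Stud. Pure Math., vol.~31, Math. Soc. Japan, 2001, pp.~51--74.

\bibitem[CWY18]{CWY18}
K.~Costello, E.~Witten, and M.~Yamazaki, \emph{Gauge theory and integrability, I}, arXiv:1709.09993.

\bibitem[DSKVW]{DSKVW}
A.~De~Sole, V.~G. Kac, D.~Valeri, and M.~Wakimoto, \emph{Local and non-local multiplicative Poisson vertex algebras and differential-difference equations}, arXiv:1809.01735.

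\bibitem[FF92]{FF92}
B.~Feigin and E.~Frenkel, \emph{Affine Kac--Moody algebras at the critical level and Gelfand--Dikii algebras}, Internat. J. Modern Phys. A \textbf{7}, Suppl. 1A (1992), 197--215.

\bibitem[GKK98]{GKK98}
M.~I. Golenishcheva-Kutuzova and V.~G. Kac, \emph{$\Gamma$-conformal algebras}, J. Math. Phys. \textbf{39} (1998), 2290--2305.

\bibitem[GKW24]{GKW24}
D.~Gaiotto, J.~Kulp, and J.~Wu, \emph{Higher operations in perturbation theory}, arXiv:2403.13049.

\bibitem[GMS04]{GMS04}
V.~Gorbounov, F.~Malikov, and V.~Schechtman, \emph{Gerbes of chiral differential operators. II}, Invent. Math. \textbf{155} (2004), 605--680.

\bibitem[HL96]{HL96}
Y.-Z. Huang and J.~Lepowsky, \emph{On the $\mathcal D$-module and formal-variable approaches to vertex algebras}, Topics in geometry, Birkh\"auser, 1996, pp.~175--202.

\bibitem[Kac98]{Kac98}
V.~Kac, \emph{Vertex algebras for beginners}, second ed., American Mathematical Society, 1998.

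\bibitem[Kon03]{Kon03}
M.~Kontsevich, \emph{Deformation quantization of Poisson manifolds}, Lett. Math. Phys. \textbf{66} (2003), 157--216.

\bibitem[Kup85]{Kup85}
B.~A. Kupershmidt, \emph{Discrete Lax equations and differential-difference calculus}, Ast\'erisque \textbf{123} (1985).

\bibitem[KZ25]{KZ25}
A.~Z. Khan and K.~Zeng, \emph{Poisson vertex algebras and three-dimensional gauge theory}, arXiv:2502.13227.

\bibitem[Li04]{Li04}
H.~Li, \emph{Vertex algebras and vertex Poisson algebras}, Commun. Contemp. Math. \textbf{6} (2004), 61--110.

\bibitem[Sur97]{Sur97}
Yu.~B. Suris, \emph{Integrable discretizations for lattice systems: local equations of motion and their Hamiltonian properties}, arXiv:solv-int/9709005.

\bibitem[Tam02]{Tam02}
D.~Tamarkin, \emph{Deformations of chiral algebras}, Proceedings of the ICM (Beijing, 2002), vol.~II, pp.~105--116, arXiv:math/0304211.

\end{thebibliography}
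\end{document}
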